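\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\metric}[2]{\langle#1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Stability and structure under spectral Ricci bounds]{Stability and structure of manifolds with spectral Ricci lower bounds}
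\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq3$ and $0\leq\gamma\leq\frac{n-1}{n-2}$, and let $M$ be a closed $n$-manifold satisfying
\[
-\gamma\Delta+\Ric\geq n-1.
\]
We prove that if $|M|\geq(1-\delta)|\Sph^n|$, then $M$ is almost isometric to the round sphere outside a set with boundary area $O(\delta^{\frac{n-1}{n-2}})$. With no assumption on the volume, we prove that most of $M$ can be cut into almost flat pieces along a hypersurface of uniformly bounded area. These are spectral counterparts of theorems of Colding and Cheeger--Colding. The range of $\gamma$ and the exponent of $\delta$ are both sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\geq3$, and let $\Ric(x)$ denote the lowest eigenvalue of its Ricci tensor at $x$. Given $\gamma\geq0$, we consider the condition
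\begin{equation}\label{eq:spectral}
\lambda_1(-\gamma\Delta+\Ric)\geq n-1,
\end{equation}
which means that $\int_M\gamma|\nabla\varphi|^2+\Ric\cdot\varphi^2\geq(n-1)\int_M\varphi^2$ for every $\varphi\in C^1(M)$. For $\gamma=0$ this is the pointwise bound $\Ric\geq n-1$, and it becomes weaker as $\gamma$ increases.

Antonelli and Xu \cite{AX1} proved that if $\gamma\leq\frac{n-1}{n-2}$, then \eqref{eq:spectral} implies $|M|\leq|\Sph^n|$, with equality only for the round sphere. The case $n=3$ goes back to \cite{CLMS}, and the inequality is used in the solution of the stable Bernstein problem in $\RR^5$ and $\RR^6$ \cite{CLMS,Mazet}. In \cite{AX2} they showed that for $\gamma>\frac{n-1}{n-2}$ strict spectral bounds survive connected sums, and they presented this as evidence of a transition at the critical value of $\gamma$.

This raises the question of how much geometry is controlled up to the critical value. When $\gamma=0$, Colding \cite{Colding96} proved that almost maximal volume forces $M$ to be Gromov--Hausdorff close to $\Sph^n$. Cheeger--Colding \cite{CC} proved that limits of such manifolds, under any lower volume bound, are covered almost everywhere by almost isometric Euclidean charts. Much of this theory has been extended to Kato bounds, see \cite{CMT}. The known proofs rely on volume doubling and on comparison estimates for geodesic balls. Condition \eqref{eq:spectral} gives far less control on distances: for $n\geq4$ and $\gamma>\frac4{n-1}$ it does not even bound the diameter \cite{AX1}.

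We show that both theorems nevertheless have counterparts in the whole range $\gamma\leq\frac{n-1}{n-2}$, endpoint included. Call a smooth map $\Phi$ \emph{$\eps$-isometric} if $(1+\eps)^{-1}|v|\leq|\dd\Phi(v)|\leq(1+\eps)|v|$ for all tangent vectors $v$. We write $|\p\Omega|$ for the $(n-1)$-dimensional Hausdorff measure of $\p\Omega$.

\begin{theorem}\label{thm:stability}
Let $n\geq3$, $0\leq\gamma\leq\frac{n-1}{n-2}$, and $\eps\in(0,1)$. There are $\delta_0,C>0$, depending only on $n,\eps$, such that the following holds. Suppose that $(M^n,g)$ satisfies \eqref{eq:spectral} and $|M|\geq(1-\delta)|\Sph^n|$, where $0<\delta\leq\delta_0$. Then there is a connected open set $\Omega\subset M$ such that:
\begin{enumerate}[label={(\roman*)}, nosep]
\item $|\p\Omega|\leq C\delta^{\frac{n-1}{n-2}}$ and $|M\setminus\Omega|\leq C\delta^{\frac n{n-2}}$,
\item there is an $\eps$-isometric embedding $\Phi:\Omega\to\Sph^n$ with $|\Sph^n\setminus\Phi(\Omega)|\leq C\delta^{\frac n{n-2}}$,
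\item $\Omega$, with its intrinsic length distance, is $\eps$-close to $\Sph^n$ in the Gromov--Hausdorff sense.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:structure}
Let $n\geq3$, $0\leq\gamma\leq\frac{n-1}{n-2}$, and $\eps\in(0,1)$. If $(M^n,g)$ satisfies \eqref{eq:spectral}, then there are an open set $\Omega\subset M$ and an $\eps$-isometric immersion $\Phi:\Omega\to\RR^n$, with
\[
|M\setminus\Omega|\leq\eps,\qquad|\p\Omega|\leq C(n,\eps).
\]
\end{theorem}

The content of Theorem \ref{thm:structure} is the uniform area bound, which says that most of $M$ is almost flat at a scale depending only on $n$ and $\eps$. We record two consequences. The first follows from Theorem \ref{thm:stability} by a diagonal argument. The second is a form of Gromov's precompactness theorem, and is proved in Section \ref{sec:structure}.

\begin{corollary}\label{cor:convergence}
Let $\gamma\leq\frac{n-1}{n-2}$. Suppose that the $n$-manifolds $M_i$ satisfy \eqref{eq:spectral} and $|M_i|\to|\Sph^n|$. Then there are open sets $\Omega_i\subset M_i$ with $|\p\Omega_i|+|M_i\setminus\Omega_i|\to0$ which, with their length distances, converge to $\Sph^n$ in the measured Gromov--Hausdorff sense.
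\end{corollary}

\begin{corollary}\label{cor:covering}
Let $\gamma\leq\frac{n-1}{n-2}$ and $\eps\in(0,1)$. Every $n$-manifold satisfying \eqref{eq:spectral} is covered, up to a set of volume $\eps$, by at most $C(n,\eps)$ balls of radius $\eps$.
\end{corollary}

These results apply, for instance, to closed two-sided stable minimal hypersurfaces of $(n+1)$-manifolds with bi-Ricci curvature at least $n-1$, which satisfy \eqref{eq:spectral} with $\gamma=1$ \cite{ShenYe}.

Both theorems come from an exact formula for the deficit in the volume inequality. Let $u$ be the first eigenfunction in \eqref{eq:spectral} for the critical $\gamma$, and let $G$ be a Green's function of $\Delta$ with pole $p$. On the round sphere, $|\nabla G|$ is a decreasing function of the distance from $p$. We invert this function and apply it to $u^{-\gamma}|\nabla G|$, obtaining a substitute $r_p$ for the distance on $M$. Proposition \ref{prop:deficit} expresses the deficit as an integral of nonnegative terms, which measure how far $r_p$ is from a spherical distance function. We then let $p$ vary. If the deficit is small, we obtain an almost parallel frame of $TM\oplus\RR$. If it is only bounded, we obtain a bounded number of Green's functions that provide coordinates on most of $M$.

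Several ingredients come from earlier work. The weights on volume and area are those of \cite{AX1}. The connection that we use belongs to the family of Li--Xia \cite{LiXia}, and is a conformal form of the one of Wylie--Yeroshkin \cite{WY}. The link between the critical $\gamma$ and the refined Kato inequality is from \cite{LiWang,BourCarron}. Monotonicity formulas for Green's functions originate with Colding \cite{Colding12}; see \cite{Manea,KimPark} for pointwise positive Ricci curvature, and \cite{CCMMR,HongWang} for gradient and radial volume estimates under spectral bounds. The bundle $TM\oplus\RR$ is a standard tool in pinching problems, see \cite{Aubry}. Convergence after removing a set of small boundary area is modeled on the work of Dong--Song \cite{DongSong} on the positive mass theorem.

\begin{remark}[The range of $\gamma$ is sharp]
Let $\gamma>\frac{n-1}{n-2}$. Join $N$ round spheres of radius $N^{-1/n}$ into a chain, attaching the tunnels of \cite[Theorem 1]{AX2} at antipodal points. The tunnels can be taken arbitrarily small. For large $N$, after a slight rescaling, the result satisfies \eqref{eq:spectral} and has volume $|\Sph^n|$. Balls of any fixed radius have volume tending to zero as $N\to\infty$, so Theorem \ref{thm:stability} and both corollaries fail. Theorem \ref{thm:structure} fails too. Indeed, an open set $U$ with an $\eps$-isometric map to $\RR^n$ satisfies $|U|^{\frac{n-1}n}\leq C|\p U|$, by the Sobolev inequality for the multiplicity function of the map. Applying this in each sphere gives $|\p\Omega|\geq cN^{1/n}$ for small $\eps$.
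\end{remark}

\begin{remark}[The exponent of the area bound is sharp for every $\gamma>0$]
Fix a small $\kappa=\kappa(n,\gamma)>0$, and let $\rho\ll\kappa$. Modify the round metric $\dd t^2+\sin^2t\,g_{\Sph^{n-1}}$ by replacing $\sin t$ with $\frac\rho\kappa\sinh\frac{\kappa t}\rho$ for $t\leq\rho$, interpolating by a cutoff on $[\rho,2\rho]$. Then $\Ric\geq n-1-C\kappa^2\rho^{-2}$ on the ball $B_{2\rho}$. The Sobolev--Poincar\'e inequality gives
\[
\int_{B_{2\rho}}\varphi^2\leq C\rho^2\int_M|\nabla\varphi|^2+C\rho^n\int_M\varphi^2,
\]
hence $\lambda_1(-\gamma\Delta+\Ric)\geq n-1-C\rho^{n-2}$. After a rescaling, Theorem \ref{thm:stability} applies with $\delta=C\rho^{n-2}$.

Suppose that $\Omega$ satisfies (ii) and $|\p\Omega|\leq\kappa'\rho^{n-1}$. By the isoperimetric inequality and Crofton's formula, some $x\in B_{\rho/2}$ is joined by geodesic segments in $\Omega$ to all points of $B(x,\rho/2)$, except for a set of volume $C\kappa'\rho^n$. These points are mapped injectively into a spherical ball of radius $(1+\eps)\rho/2$. Since $B(x,\rho/2)$ is a hyperbolic ball, comparing volumes gives $1+c\kappa^2-C\kappa'\leq(1+\eps)^{2n}$. This is false for $\eps,\kappa'\ll\kappa^2$. Thus $|\p\Omega|\geq c\,\delta^{\frac{n-1}{n-2}}$ when $\eps$ is small, and in particular one cannot take $\Omega=M$.
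\end{remark}

\section{Proof of Theorem \ref{thm:stability}}\label{sec:stability}

\subsection{Notations and setups}\label{sec:setup}

This subsection makes no assumption on $|M|$, and is used for both theorems. Since \eqref{eq:spectral} weakens as $\gamma$ grows, we take $\gamma=\frac{n-1}{n-2}\in(1,2]$ from now on. Approximate the function $\Ric$ from below by a smooth function, take the corresponding first eigenfunction, and multiply $g$ by a constant arbitrarily close to $1$. This changes $\delta$ and $\eps$ as little as we like, so we may assume that there is $u\in C^\infty(M)$ with
\begin{equation}\label{eq:u}
\min u=1,\qquad-\gamma\Delta_gu+\Ric\cdot u\geq(n-1)u.
\end{equation}
Set
\[
\ell:=\log u,\qquad h:=u^{2\gamma-4}g,\qquad\dd\mu:=u^{2\gamma-2}\,\dd V_g=u^{n-1}\,\dd V_h,\qquad m:=\mu(M).
\]
\emph{From now on, inner products, norms and $\nabla$ refer to $h$, while integrals, Sobolev norms and $\Div$ refer to $\mu$.} Volumes and areas written as $|\cdot|$ still refer to $g$. Since $u\geq1$ and $|\nabla f|\,\dd\mu=u^\gamma|\nabla^gf|_g\,\dd V_g$, we have
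\begin{equation}\label{eq:coarea}
|E|\leq\mu(E),\qquad\int_\RR|\{f=t\}|\,\dd t\leq\int_M|\nabla f|.
\end{equation}
Unless otherwise stated, $c,C$ are positive constants that depend only on $n$.

Define a torsion-free connection by
\begin{equation}\label{eq:D}
D_XY:=\nabla_XY+(X\ell)Y+(Y\ell)X-2\metric XY\nabla\ell.
\end{equation}
We write $DX$ for the endomorphism $Y\mapsto D_YX$. Its trace is $\Div X$.

\begin{lemma}\label{lem:Ricci}
For every tangent vector $X$ we have
\[
\cR(X):=\Ric^D(X,X)-(n-1)|X|^2-\gamma|X\wedge\nabla\ell|^2\geq0.
\]
\end{lemma}
\begin{proof}
In this proof, indices refer to $g$. With $\phi=\ell/(n-2)$ we have $D=\nabla^g+S$, where $S^k_{ij}=\phi_i\delta^k_j+\phi_j\delta^k_i-(n-1)g_{ij}\phi^k$. We compute
\begin{gather*}
S^k_{kj}=2\phi_j,\qquad\nabla^g_kS^k_{ij}=2\phi_{ij}-(n-1)\Delta_g\phi\,g_{ij},\\
S^k_{il}S^l_{kj}=(n^2-3n+6)\phi_i\phi_j-2(n-1)|\dd\phi|_g^2\,g_{ij}.
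\end{gather*}
Inserting these in $\Ric^D_{ij}=\Ric^g_{ij}+\nabla^g_kS^k_{ij}-\nabla^g_iS^k_{kj}+S^k_{kl}S^l_{ij}-S^k_{il}S^l_{kj}$ and using \eqref{eq:u},
\[
\Ric^D=\Ric^g-\gamma\Delta_g\ell\,g-\gamma\,\dd\ell^2\geq(n-1)g+\gamma\big(|\dd\ell|_g^2\,g-\dd\ell^2\big).
\]
The last bracket is conformally invariant, and $g\geq h$.
\end{proof}

We will use two identities for a vector field $X$. The first is the Bochner formula of $D$, and the second follows directly from \eqref{eq:D}:
\begin{align}
\Div\big(D_XX-(\Div X)X\big)&=\Ric^D(X,X)+\tr\big((DX)^2\big)-(\Div X)^2,\label{eq:Bochner}\\
\tfrac12\,Y|X|^2&=\metric{D_YX}X-\metric{X\wedge\nabla\ell}{X\wedge Y}.\label{eq:norm}
\end{align}

Next, for $t\in(0,\pi)$ define the model functions
\begin{equation}\label{eq:model}
z:=\frac{\int_t^\pi\sin^{n-1}s\,\dd s}{\sin^{n-1}t},\qquad k:=-\frac{z'}z=(n-1)\cot t+\frac1z,\qquad w:=kz\sin^2t.
\end{equation}
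Writing $z=\int_0^{\pi-t}(\cos s+\sin s\cot t)^{n-1}\dd s$, we see that $z'<0$. As $t\to0$ we have $z\sim\omega t^{1-n}$, where $\omega=|\Sph^n|/|\Sph^{n-1}|$. At $t=\pi$, the function $z$ is smooth, with $z(\pi)=0$ and $z'(\pi)=-1/n$. Therefore $z:(0,\pi]\to[0,\infty)$ is a diffeomorphism, and
\begin{equation}\label{eq:model_bounds}
0<k\sin t\leq C,\qquad w\geq c\,t^{-n}\sin^2t.
\end{equation}

Given $p\in M$, let $G=G_p$ solve $\Delta_gG=u^{2\gamma-2}-m\delta_p$, and set $Z:=-u^{-2}\nabla G$. Then $\Div Z=-1$ away from $p$, and for Lipschitz functions $f$ we have
\begin{equation}\label{eq:flux}
\int_M\metric Z{\nabla f}=\int_Mf-mf(p).
\end{equation}
Since $\Div Z\ne0$, the set $\{Z=0\}$ has measure zero. Define $r=r_p$, $\nu=\nu_p$ and $e$ by
\[
z(r)=|Z|,\qquad\nu:=Z/|Z|,\qquad e:=\nabla r-\nu,
\]
and put $r(p)=0$, $e_\nu:=\metric e\nu$. On $\{0<r<\pi\}$, let $\zeta$ and $b$ be the components of $\nabla\log|Z|$ and $\nabla\ell$ orthogonal to $\nu$, and let $H:=\Div\nu$. As $u^2|Z|\nu$ is a gradient, we have $\nabla_\nu\nu=\zeta+2b$. Hence \eqref{eq:D} gives
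\begin{equation}\label{eq:Dnu}
D_\nu\nu=\zeta,\qquad D_Y\nu=\frac H{n-1}Y+AY+\metric bY\nu\quad\text{for }Y\perp\nu,
\end{equation}
where $A$ is symmetric and trace-free on $\nu^\perp$. From $|Z|=z(r)$ and $\Div Z=-1$ we get
\begin{equation}\label{eq:zetaH}
\zeta=-k(e-e_\nu\nu),\qquad H=k\metric{\nabla r}\nu-\frac1z=(n-1)\cot r+ke_\nu.
\end{equation}
Here and below, model functions are evaluated at $r$. Finally, set
\[
Q=Q_p:=\cR(\nu)+|A|^2+\gamma\Big|b+\frac\zeta\gamma\Big|^2,\qquad\theta_p:=u(p)\Big(\frac{|\Sph^n|}m\Big)^{\frac1{n-1}}.
\]
Everything that follows rests on the next formula, which is proved in Section \ref{sec:Green}.

\begin{prop}\label{prop:deficit}
There is a function $a:(0,\pi)\to[c,\infty)$, depending only on $n$, such that for every $p\in M$,
\begin{equation}\label{eq:deficit}
\int_Ma|e|^2+wQ=(n-1)^2\,m\,(\theta_p-1).
\end{equation}
\end{prop}

Choosing $p$ with $u(p)=1$, we recover the inequality $|M|\leq m\leq|\Sph^n|$ of \cite{AX1}.

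We also need to know that the sublevel sets of $r_p$ behave like balls. For $\Lambda\geq1$, let
\[
\cP_\Lambda:=\{p:\theta_p\leq\Lambda\},\qquad\cB_p(\eta):=\{r_p<\eta\},\qquad\cA_p(\eta):=\{\eta/2\leq r_p<\eta\}.
\]
The proof of the following lemma is also in Section \ref{sec:Green}.

\begin{lemma}\label{lem:balls}
Suppose $\cP_\Lambda\ne\emptyset$. There are $c,C,\eta_0>0$ depending only on $n,\Lambda$ such that, for all $\eta\in(0,\eta_0]$, $p\in\cP_\Lambda$, $x\in M$, and all Lipschitz $f$ with mean value $\bar f$:
\begin{gather}
\|f-\bar f\|_{L^{2n/(n-2)}}\leq C\|\nabla f\|_{L^2},\label{eq:Sobolev}\\
c\eta^n\leq\mu(\cB_p(\eta))\leq C\eta^n,\qquad\int_{\cA_p(\eta)}|\nabla r_p|^2\leq C\eta^n,\label{eq:ball_size}\\
\mu\big(\{q\in\cP_\Lambda:x\in\cB_q(\eta)\}\big)\leq C\eta^n,\label{eq:overlap}\\
\int_{\cP_\Lambda}\Big(\int_{\cB_q(\eta)}|f-f(q)|^2\Big)\dd\mu(q)\leq C\eta^{n+2}\int_M|\nabla f|^2.\label{eq:pseudoPoincare}
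\end{gather}
\end{lemma}

For a section $\sigma=(X,F)$ of $TM\oplus\RR$, let $|\sigma|^2=|X|^2+F^2$ and
\[
\cE(\sigma)^2:=|DX-F\Id|^2+|\nabla F+X|^2+\gamma|X\wedge\nabla\ell|^2+\cR(X).
\]
By Lemma \ref{lem:Ricci}, $\cE$ is a pointwise seminorm on sections. By \eqref{eq:norm},
\begin{equation}\label{eq:Kato}
\big|\nabla|\sigma|^2\big|\leq C|\sigma|\,\cE(\sigma).
\end{equation}
To each pole $p$ we associate the unit section
\[
\sigma_p=(X_p,F_p):=(\sin r_p\cdot\nu_p,\ \cos r_p).
\]

\begin{lemma}\label{lem:section}
The section $\sigma_p$ is Lipschitz, and $\int_M\cE(\sigma_p)^2\leq C(\theta_p-1)$.
\end{lemma}
\begin{proof}
Away from $p$, both $r$ and $X_p=\frac{\sin r}{z}Z$ are locally Lipschitz. Near $p$ we use the asymptotics \eqref{eq:asymptotics} below. We have $\nabla F_p+X_p=-\sin r\cdot e$ and $|X_p\wedge\nabla\ell|=\sin r\,|b|$. Moreover, \eqref{eq:Dnu} and \eqref{eq:zetaH} give
\[
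|DX_p-F_p\Id|\leq|e|+\sin r\,\big(k|e|+|A|+|\zeta|+|b|\big).
\]
Since $|\zeta|\leq k|e|$ and $|b|\leq|\zeta|+\sqrt Q$, it follows from \eqref{eq:model_bounds} that $\cE(\sigma_p)^2\leq C(|e|^2+wQ)$. Now apply \eqref{eq:deficit}.
\end{proof}

\subsection{Removing the bad set}

For the rest of Section \ref{sec:stability}, assume that $|M|\geq(1-\delta)|\Sph^n|$.

\begin{prop}\label{prop:map}
If $\delta\leq c$, there are a smooth function $f\geq0$ with $\|f\|_{W^{1,2}}^2\leq C\delta$, and a smooth map $\Phi:\{f<c\}\to\Sph^n$, such that $|\Phi^*g_{\Sph^n}-g|_g\leq Cf$.
\end{prop}

We first deduce the theorem from this proposition, which is then proved in Section \ref{sec:map}.

\begin{proof}[Proof of Theorem \ref{thm:stability}]
We may assume that $\eps$ is small in terms of $n$, and it suffices to prove (iii) with $C\eps$ in place of $\eps$. Let $\delta$ be small in terms of $n,\eps$, and put $\alpha:=\delta^{\frac{n-1}{n-2}}$. Constants $C_\eps$ depend on $n,\eps$.

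By \eqref{eq:Sobolev} with $\Lambda=2$, we have $\mu(\{f>c\eps\})\leq C_\eps\delta^{\frac n{n-2}}$, and therefore $\int_{\{f>c\eps\}}|\nabla f|\leq C_\eps\alpha$. By \eqref{eq:coarea} there is a regular value $t\in(c\eps,2c\eps)$ such that $\Omega_0:=\{f<t\}$ satisfies
\[
|\p\Omega_0|\leq C_\eps\alpha,\qquad|M\setminus\Omega_0|\leq C_\eps\alpha^{\frac n{n-1}}.
\]
With $c$ chosen small, $\Phi$ is $\eps$-isometric near $\overline{\Omega_0}$.

Let $\Sigma:=\Phi(\p\Omega_0)$ and $N(y):=\#(\Omega_0\cap\Phi^{-1}(y))$. The function $N$ is locally constant off $\Sigma$. Its total variation is at most $C_\eps\alpha$, by the divergence theorem on $(\Omega_0,\Phi^*g_{\Sph^n})$. The Sobolev inequality on $\Sph^n$ gives an integer $N_0$ with
\begin{equation}\label{eq:multiplicity}
\int_{\Sph^n}|N-N_0|\leq\int_{\Sph^n}|N-N_0|^{\frac n{n-1}}\leq C_\eps\alpha^{\frac n{n-1}}.
\end{equation}
Since $\int_{\Sph^n}N=(1+O(\eps))|\Omega_0|$, we must have $N_0=1$. Set $E:=\{N=1\}\setminus\Sigma$.

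We now shrink $E$ to control its intrinsic distance. Say that two points of $\Sph^n$ see each other if they are joined by a minimizing geodesic that avoids $\Sigma$. By Crofton's formula, the pairs that do not see each other have measure at most $C_\eps\alpha$. Let $v$ be one third of the volume of a ball of radius $\eps^2$, and call $y$ \emph{good} if it sees all points outside a set of volume $v$. The points that are not good have volume at most $C_\eps\alpha$. Good points see points of $E$, hence lie in $E$. Two good points $y,y'$ both see some point within distance $\eps^2$ of their midpoint, so they are joined in $E$ by a path of length at most $d(y,y')+2\eps^2$.

Choose a finite $\eps^2$-dense set $\mathcal N$ of good points. Let $\Gamma$ be the union of these paths over all pairs in $\mathcal N$ at distance at most $2\eps$. By subdividing geodesics into arcs of length at most $\eps$, we see that any $y,y'\in\mathcal N$ are joined in $\Gamma$ by a path of length at most $d(y,y')+C\eps$. Let $\varrho:E\to[0,\infty]$ be the distance to $\Gamma$ within $E$. Good points have $\varrho\leq3\eps^2<\eps$. So the coarea formula gives $t'\in(\eps,2\eps)$ with $|\{\varrho=t'\}|\leq C_\eps\alpha$.

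The set $E':=\{\varrho<t'\}$ is open, connected and $\eps^2$-dense. Each of its points is joined to $\mathcal N$ by a path in $E'$ of length at most $C\eps$. Thus its intrinsic distance exceeds the spherical one by at most $C\eps$. Since $\p E'\subset\Sigma\cup\{\varrho=t'\}$, we have $|\p E'|\leq C_\eps\alpha$. The isoperimetric inequality then gives $|\Sph^n\setminus E'|\leq C_\eps\alpha^{\frac n{n-1}}$.

Let $\Omega:=\Omega_0\cap\Phi^{-1}(E')$. Then $\Phi:\Omega\to E'$ is an $\eps$-isometric diffeomorphism, which proves (ii) and (iii). By \eqref{eq:multiplicity}, $|\Omega_0\setminus\Omega|\leq C\int_{\Sph^n\setminus E'}N\leq C_\eps\alpha^{\frac n{n-1}}$. Finally, $N$ is lower semicontinuous, so $N\leq1$ on $\p E'$. Hence $\Phi$ maps $\p\Omega\cap\Omega_0$ injectively into $\p E'$, and $|\p\Omega|\leq|\p\Omega_0|+C|\p E'|\leq C_\eps\alpha$. This proves (i).
\end{proof}

\subsection{Proof of Proposition \ref{prop:map}}\label{sec:map}

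We say that a Lipschitz function is \emph{small} if its squared $W^{1,2}$ norm is at most $C\delta$. Note that
\[
\int_M(1-u^{2-2\gamma})=m-|M|\leq\delta|\Sph^n|.
\]
So there is a set $\cP$ with $\mu(\cP)\geq m/2$ on which $u\leq1+C\delta$, and hence $\theta_p\leq1+C\delta$. We apply Lemma \ref{lem:balls} with $\Lambda=2$.

\begin{lemma}\label{lem:frame}
There are Lipschitz sections $\sigma^0,\dots,\sigma^n$ such that $\int_M\cE(\sigma^i)^2\leq C\delta$ and the functions $\metric{\sigma^i}{\sigma^j}-\delta_{ij}$ are small.
\end{lemma}
\begin{proof}
For $p,q\in\cP$, let $d_{pq}^2$ be the mean value of $|\sigma_p-\sigma_q|^2$. By Lemma \ref{lem:section}, \eqref{eq:Kato} and \eqref{eq:Sobolev}, the function $|\sigma_p-\sigma_q|^2-d_{pq}^2$ is small.

Let $\eta=\eta(n)$ be a small constant to be fixed, and take $\delta$ small in terms of $\eta$. If $d_{pq}<2\eta$, then $|\sigma_p-\sigma_q|<3\eta$ outside a set of measure $C\delta\eta^{-4}$. Since $r_p$ is the angle between $\sigma_p$ and $(0,1)$, we have $|r_p-r_q|<5\eta$ outside that set. By \eqref{eq:ball_size}, the set $\cB_p(6\eta)$ then contains at least half of the measure of $\cB_q(\eta)$. Integrating \eqref{eq:overlap} over $x\in\cB_q(\eta)$, we obtain
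\[
\mu\big(\{p\in\cP:d_{pq}<2\eta\}\big)\leq C\eta^n\qquad\text{for every }q\in\cP,
\]
with $C$ independent of $\eta$. We can therefore select $\lceil c\eta^{-n}\rceil$ poles in $\cP$ such that $d_{pq}\geq2\eta$ for any two of them.

Choose $x_0\in M$ such that $|\sigma_p-\sigma_q|^2(x_0)=d_{pq}^2+O_\eta(\sqrt\delta)$ for all the selected pairs. The unit vectors $\sigma_p(x_0)\in T_{x_0}M\oplus\RR$ are $\eta$-separated, so at most $C\eta^{1-n}$ of them lie within distance $\eta$ of a given linear hyperplane. Fix $\eta$ so that this number is less than $c\eta^{-n}$. Then we can successively pick $n+1$ of the vectors, each at distance at least $\eta$ from the span of the previous ones. The Gram--Schmidt process gives linear combinations $\sigma^i$ of the corresponding sections, with bounded constant coefficients, that are orthonormal at $x_0$. These have the required properties.
\end{proof}

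The differentials of the scalar parts of the $\sigma^i$ are controlled only in $L^2$, which is not enough to bound the area of the bad set. We therefore replace the vector parts by multiples of gradients.

\begin{lemma}\label{lem:gradient}
There are smooth functions $\psi^i,F^i$, $0\leq i\leq n$, such that the sections $\tau^i=(Y^i,F^i)$ with $Y^i:=-u^{-3}\nabla\psi^i$ satisfy
\[
\int_M\cE(\tau^i)^2+|\tau^i-\sigma^i|^2\leq C\delta.
\]
\end{lemma}
\begin{proof}
Write $\sigma^i=(X,F)$. Since $|\Div X-nF|\leq C\cE(\sigma^i)$, the mean value of $F$ is $O(\sqrt\delta)$. After a change of size $O(\sqrt\delta)$ in $W^{1,2}$, we may thus assume that $F$ is smooth and has mean zero. Solve $\Div Y=nF$ with $Y=-u^{-3}\nabla\psi$. By \eqref{eq:D}, the endomorphism $DY$ is symmetric; this choice of weight is the one in \cite{LiXia}.

Let $V$ be any Lipschitz vector field, and $B:=DV-F\Id$. Integrating \eqref{eq:Bochner} and integrating $F\Div V$ by parts, we get
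\begin{multline*}
\int_M\tr(B^2)-(\tr B)^2+(n-1)|\nabla F+V|^2+\gamma|V\wedge\nabla\ell|^2+\cR(V)\\
=(n-1)\int_M|\nabla F|^2-nF^2.
\end{multline*}
The right hand side does not depend on $V$, and taking $V=X$ shows that it is at most $C\delta$. For $V=Y$, the tensor $B$ is symmetric and trace-free, so the left hand side is at least $\int_M\cE(Y,F)^2$. Finally, $|Y-X|\leq|\nabla F+Y|+|\nabla F+X|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:map}]
By \eqref{eq:Kato} and the last two lemmas, the function
\[
f:=\sum_i\big||\tau^i|-1\big|+\sum_{i<j}\big||\tau^i+\tau^j|-\sqrt2\big|
\]
is small. On $\{f<c\}$, the square matrix with rows $(Y^i,F^i)$ is $O(f)$-close to an orthogonal matrix. Looking at its columns, we find for unit vectors $v$ that
\begin{equation}\label{eq:columns}
\begin{gathered}
\sum_i\metric{Y^i}v^2=1+O(f),\qquad\sum_i(F^i)^2=1+O(f),\\
\sum_iF^i\metric{Y^i}v=O(f).
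\end{gathered}
\end{equation}

We will enlarge $f$ and decrease $c$ finitely many times, using the following observation. Suppose that $\phi$ is Lipschitz and $\int_{\{f<c\}}|\nabla\phi|^2\leq C\delta$. Let $\chi$ be a cutoff equal to $1$ on $[0,c/2]$ and to $0$ on $[c,\infty)$, and let $T$ be the truncation to $[-1,1]$. Choose a constant $\phi_0$ so that $\chi(f)\,T(\phi-\phi_0)$ has mean zero. This function is small by \eqref{eq:Sobolev}. After adding its absolute value to $f$ and halving $c$, we have $|\phi-\phi_0|\leq f$ on $\{f<c\}$.

By \eqref{eq:columns}, $|\nabla\ell|^2\leq\sum_i|Y^i\wedge\nabla\ell|^2$ on $\{f<c\}$, so the observation applies to $\phi=\ell$. The resulting constant is $O(\sqrt\delta)$, since $\ell\leq C\delta$ on $\cP$ and $f\leq C\sqrt\delta$ somewhere in $\cP$. Adding $C\sqrt\delta$ to $f$, we get $0\leq\ell\leq f$ on $\{f<c\}$. Next,
\[
\nabla(\psi^i-F^i)=-(u^3-1)Y^i-(\nabla F^i+Y^i),
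\]
so the observation also applies to each $\psi^i-F^i$. After subtracting constants from the $\psi^i$, we arrive at
\[
\psi^i=F^i+O(f),\qquad\nabla\psi^i=-Y^i+O(f),\qquad h=(1+O(f))g\qquad\text{on }\{f<c\}.
\]
Let $\Psi:=(\psi^0,\dots,\psi^n)$ and $\Phi:=\Psi/|\Psi|$. Then \eqref{eq:columns} gives $|\Phi^*g_{\Sph^n}-g|_g\leq Cf$. To finish, replace $f$ by a larger function that is smooth and still small.
\end{proof}

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

We keep the notation of Section \ref{sec:setup}. If $|M|\leq\eps$ we can take $\Omega=\emptyset$, so assume that $m\geq|M|>\eps$. Since $\int_Mu^{2\gamma-2}\,\dd V_g\leq|\Sph^n|$, there is $\Lambda=\Lambda(n,\eps)$ such that $\cP:=\cP_\Lambda$ satisfies $|M\setminus\cP|\leq\eps/2$. In this section, constants may depend on $n$ and $\eps$. By Lemma \ref{lem:section} and \eqref{eq:norm}, for $p,q\in\cP$ we have
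\begin{equation}\label{eq:bounded}
\int_M|DX_p|^2+|X_p\wedge\nabla\ell|^2+|\nabla F_p|^2+\big|\nabla\metric{X_p}{X_q}\big|^2\leq C.
\end{equation}
The main point is that boundedly many of the fields $X_p$ span the tangent space on most of $\cP$. The next lemma raises the rank by one. It uses that the small level sets of $r_p$ are almost umbilic with large mean curvature, so that their normals cannot stay in a slowly varying proper subspace.

\begin{lemma}\label{lem:rank}
Let $0\leq j<n$ and $p_1,\dots,p_j\in\cP$. Set $W:=X_{p_1}\wedge\dots\wedge X_{p_j}$ (so $W=1$ if $j=0$), and
\[
S:=\int_\cP|W\wedge X_p|^2\,\dd\mu(p).
\]
For all $\tau,\kappa>0$ there is $s=s(n,\eps,\tau,\kappa)>0$ such that
\[
\mu\big(\cP\cap\{|W|^2\geq2\tau,\ S\leq s\}\big)\leq\kappa.
\]
\end{lemma}
\begin{proof}
Constants may now depend on $\tau$, but not on $\kappa$. By \eqref{eq:bounded}, the functions $|W|^2$ and $S$ are bounded in $W^{1,2}$. Thus for $s\in(0,1]$ there is a Lipschitz function $0\leq\chi\leq1$ with $\|\nabla\chi\|_{L^2}\leq C/s$, which equals $1$ on $\{|W|^2\geq2\tau,\,S\leq s\}$ and vanishes outside $\{|W|^2>\tau,\,S<2s\}$.

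On $\{|W|^2\geq\tau\}$, let $\Pi$ be the orthogonal projection onto the complement of $X_{p_1},\dots,X_{p_j}$. Fix $p\in\cP$, and write $r=r_p$, $\nu=\nu_p$. For any vector field $X$, \eqref{eq:D} gives
\[
\Div\big(\metric\nu XX\big)=\metric{D_X\nu}X+\metric\nu X\Div X+\metric\nu{D_XX}+\metric{X\wedge\nabla\ell}{X\wedge\nu}.
\]
Now $\Id-\Pi$ is a combination of the tensors $\metric\cdot XX$ with $X=X_{p_i}+X_{p_l}$, and the coefficients are linear in the inverse of the Gram matrix of the $X_{p_i}$. Hence, by \eqref{eq:bounded},
\[
\big|\Div(\Pi\nu)-\tr(\Pi\circ D\nu)\big|\leq\beta,
\]
where $\beta$ is a function independent of $p$ with $\|\beta\|_{L^2}\leq C$.

Let $\eta$ be small, and put $\rho:=1+|\nabla r|$. On $\cA_p(\eta)$ we have $|H|+|\zeta|\leq C\rho/\eta$ by \eqref{eq:zetaH}, and $|b|\leq|\zeta|+\sqrt Q$. So \eqref{eq:Dnu} yields
\begin{equation}\label{eq:divPi}
\Big|\Div(\Pi\nu)-\frac{n-j}{n-1}H\Big|\leq C\Big(\frac\rho\eta|\Pi\nu|+\sqrt Q+\beta\Big).
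\end{equation}
Let $\varphi(t)$ be a standard cutoff, equal to $1$ for $t\leq\eta/2$ and to $0$ for $t\geq\eta$. Set $\vartheta:=-\varphi'z/k$, so that $|\vartheta|+\eta|\vartheta'|\leq C\eta^{1-n}$. By \eqref{eq:zetaH} we have $\vartheta H=-\metric Z{\nabla\varphi(r)}+\varphi'/k$. Thus \eqref{eq:flux} and \eqref{eq:ball_size} give
\[
\int_M\vartheta H=m+O(\eta^n)\geq m/2.
\]
On the other hand, $\int_M\Div(\chi\vartheta\,\Pi\nu)=0$, which together with \eqref{eq:divPi} bounds $\int_M\chi\vartheta H$. Comparing the two integrals, we obtain
\[
\chi(p)\leq\frac C{\eta^n}\int_{\cA_p(\eta)}\rho\,|\chi-\chi(p)|+\rho\,\chi|\Pi\nu|+\eta\big(\sqrt Q+\beta+|\nabla\chi|\big).
\]

We integrate this over $p\in\cP$, and apply the Cauchy--Schwarz inequality with \eqref{eq:ball_size}--\eqref{eq:pseudoPoincare}. For the second term, note that $|W\wedge X_p|=|W|\sin r_p\,|\Pi\nu_p|$. So at points $x$ with $\chi(x)>0$,
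\[
\eta^{-n}\int_{\{p\in\cP:\,x\in\cA_p(\eta)\}}|\Pi\nu_p(x)|^2\,\dd\mu(p)\leq C\min\big\{1,\ \eta^{-n-2}S(x)\big\}.
\]
For any $s'\in(0,s)$, the outcome is
\begin{multline}\label{eq:rank}
\Big(\int_\cP\chi\Big)^2\leq C\Big[\frac{\eta^2}{s^2}+\frac{s'}{\eta^{n+2}}+\mu\big(\{2s'\leq S<2s\}\big)\\
+\eta^{2-n}\int_\cP\Big(\int_{\cA_p(\eta)}Q_p\Big)\dd\mu(p)\Big].
\end{multline}

We may assume that $\kappa$ is small. Define $s_1:=1$, $\eta_i:=\kappa s_i$, $s_{i+1}:=\kappa^2\eta_i^{n+2}$, and use \eqref{eq:rank} with $(s,\eta,s')=(s_i,\eta_i,s_{i+1})$. The first two terms in the bracket equal $\kappa^2$. The sum over $i$ of the third term is at most $m$. The sum of the fourth is at most $C$, by \eqref{eq:deficit} and \eqref{eq:model_bounds}, because the sets $\cA_p(\eta_i)$ are disjoint. Hence $\int_\cP\chi\leq C\kappa$ for some $i\leq i_0:=\lceil\kappa^{-2}\rceil$. This proves the lemma with $s=s_{i_0}$ and $C\kappa$ in place of $\kappa$, which suffices.
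\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We claim that for $0\leq j\leq n$ and $\kappa>0$, there are $\tau>0$ and a list of at most $N$ elements of $\cP^j$, with $\tau,N$ depending only on $n,\eps,\kappa$, such that
\[
\max_{\text{list}}|X_{p_1}\wedge\dots\wedge X_{p_j}|^2\geq2\tau\qquad\text{on $\cP$, outside a set of $\mu$-measure $\kappa$.}
\]
This is trivial for $j=0$. Assume it for $j$ and $\kappa/2$, and apply Lemma \ref{lem:rank} to each element of the list with $\kappa/(4N)$. At a point where $S>s$, the poles $p\in\cP$ with $|W\wedge X_p|^2\geq s/(2m)$ have measure at least $s/2$. If we pick a sufficiently large but bounded number of poles in $\cP$ at random, the expected measure of the points of $\{S>s\}$ at which none of them has this property is less than $\kappa/(4N)$. This proves the claim for $j+1$.

Take $j=n$ and $\kappa=\eps/2$. We obtain a set $\mathcal F\subset\cP$ of at most $C$ poles, such that
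\[
\mathcal D:=\sum_{p_1,\dots,p_n\in\mathcal F}|X_{p_1}\wedge\dots\wedge X_{p_n}|^2\geq2\tau\quad\text{and}\quad u\leq\Lambda
\]
on a set $E$ with $|M\setminus E|\leq\eps$. On $\{\mathcal D\geq\tau/2\}$ we have $|\nabla\ell|\leq C\sum_{p\in\mathcal F}|X_p\wedge\nabla\ell|$. Let $\chi$ be a cutoff equal to $0$ on $[0,\tau/2]$ and to $1$ on $[\tau,\infty)$. By \eqref{eq:bounded}, the functions
\[
F_p,\qquad\metric{X_p}{X_q},\qquad\chi(\mathcal D)\min\{\ell,1+\log\Lambda\}\qquad(p,q\in\mathcal F)
\]
are bounded in $L^\infty$ and in $W^{1,2}$.

Let $\eta>0$ be small. Approximate these functions by smooth ones, to within $\eta$ in both norms. Cut $M$ along the level sets of each approximation, at an arithmetic progression of regular values with step $\eta$. By \eqref{eq:coarea}, the progressions can be chosen so that the total area is at most $C/\eta$. On each resulting open piece, all the original functions oscillate by at most $3\eta$. Let $\Omega$ be the union of the pieces that meet $E$. Then $|M\setminus\Omega|\leq\eps$ and $|\p\Omega|\leq C/\eta$.

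Fix a piece of $\Omega$. For small $\eta$ we have $\mathcal D\geq\tau$ on it, so $\ell$ is bounded and oscillates by at most $3\eta$. Also, there are $p_1,\dots,p_n\in\mathcal F$ with $|X_{p_1}\wedge\dots\wedge X_{p_n}|\geq c$ on the whole piece, and in particular $\sin r_{p_i}\geq c$. Since
\[
\nabla G_p=-u^2\,\frac{z(r_p)}{\sin r_p}\,X_p,
\]
the matrix $g(\dd G_{p_i},\dd G_{p_l})$ is uniformly positive definite on the piece, and oscillates by at most $C\eta$. Composing $(G_{p_1},\dots,G_{p_n})$ with a linear map, we get a $C\eta$-isometric map from the piece to $\RR^n$. Choosing $\eta=\eta(n,\eps)$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covering}]
Take $\Omega,\Phi$ from the proof above, with $\eps/2$ in place of $\eps$. The flat metric $\Phi^*g_{\RR^n}$ extends smoothly past the boundary of each piece. So the unit vectors whose flat geodesic leaves $\Omega$ before time $s$ have measure at most $Cs$, by the area formula. Hence at all $x\in\Omega$ outside a set of volume $Cs$, half of the geodesics survive until time $s$. Their images under $\Phi$ are distinct segments, so $|B(x,2s)|\geq cs^n$. As $|M|\leq|\Sph^n|$, a maximal $4s$-separated set of such points has at most $Cs^{-n}$ elements. Now take $s=s(n,\eps)$ small.
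\end{proof}

\section{Estimates for the Green's function}\label{sec:Green}

It remains to prove Proposition \ref{prop:deficit} and Lemma \ref{lem:balls}. Put
\[
H_0:=(n-1)\cot t,\qquad a:=-kw'-k^2w/\gamma.
\]

\begin{lemma}\label{lem:model}
We have $kw'/w=H_0'-(n-3)k\cot t$ and $a\geq c$ on $(0,\pi)$. Moreover, $a\sim(n-1)^2\omega\,t^{2-n}$ as $t\to0$.
\end{lemma}
\begin{proof}
By \eqref{eq:model}, $k'=H_0'+k/z$ and $w'/w=k'/k-k+2\cot t$. This gives the first identity. Substituting it and $k=H_0+1/z$ in the definition of $a$, we find
\begin{equation}\label{eq:a}
a=\frac{(n-1)w}{z^2}\Big(z^2-z\cot t-\frac{n-2}{(n-1)^2}\Big).
\end{equation}
Let $U:=\int_t^\pi\sin^{n-1}s\,\dd s$. The strict Cauchy--Schwarz inequality and an integration by parts give
\begin{align*}
\frac{\sin^{2n-2}t}{(n-1)^2}=\Big(\int_t^\pi\sin^{n-2}s\cos s\,\dd s\Big)^2&<U\int_t^\pi\sin^{n-3}s\cos^2s\,\dd s\\
&=\frac{U\,(U-\sin^{n-2}t\cos t)}{n-2}.
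\end{align*}
This says exactly that the bracket in \eqref{eq:a} is positive. Finally, \eqref{eq:a} shows that $a\to\frac1{n-1}$ as $t\to\pi$, and that $a\sim(n-1)w\sim(n-1)^2\omega\,t^{2-n}$ as $t\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deficit}]
On $\{0<r<\pi\}$, let $V:=D_\nu\nu-H\nu=\zeta-H\nu$. By \eqref{eq:Dnu},
\[
\tr\big((D\nu)^2\big)=\frac{H^2}{n-1}+|A|^2+2\metric b\zeta.
\]
Since $\Ric^D(\nu,\nu)=n-1+\gamma|b|^2+\cR(\nu)$, formula \eqref{eq:Bochner} becomes
\[
\Div V=n-1+Q-|V|^2/\gamma.
\]
By \eqref{eq:zetaH} we have $V=-H_0\nu-ke$ and $\Div(H_0\nu)=H_0'(1+e_\nu)+H_0(H_0+ke_\nu)$. Using $H_0'+\frac{H_0^2}{n-1}+n-1=0$, we obtain
\[
-\Div(ke)=Q-\frac{k^2}\gamma|e|^2+\big(H_0'-(n-3)k\cot r\big)e_\nu.
\]
Multiply by $w$, and note that $\metric{\nabla w(r)}{ke}=kw'(e_\nu+|e|^2)$. The terms linear in $e$ cancel by Lemma \ref{lem:model}, and we are left with
\begin{equation}\label{eq:pointwise}
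-\Div(wke)=a|e|^2+wQ.
\end{equation}

The set $\{r=\pi\}$ contributes nothing when we integrate by parts. Indeed, $e$ and $\nabla r$ are bounded near it, and $wk=O(\pi-r)$. So a cutoff in $r$ that varies on $\{\eta<\pi-r<2\eta\}$ produces an error bounded by a constant times the measure of this set, which tends to zero with $\eta$.

Near the pole, $G\sim\frac m{(n-2)|\Sph^{n-1}|}d_g(p,\cdot)^{2-n}$, and this standard expansion can be differentiated twice; see for instance \cite[Section 3]{AX2}. In terms of $s:=d_h(p,\cdot)$ it gives $|Z|\sim m\,u(p)^{1-n}|\Sph^{n-1}|^{-1}s^{1-n}$. Comparing with $z\sim\omega t^{1-n}$, we get
\begin{equation}\label{eq:asymptotics}
r\sim\theta_ps,\qquad\nabla r=\theta_p\nabla s+o(1),\qquad\nu=\nabla s+o(1),\qquad|\nabla\nu|=O(s^{-1}).
\end{equation}
Since $wk\sim(n-1)^2z$, the flux of $wke$ out of a small ball around $p$ tends to $(n-1)^2m(\theta_p-1)$. The right hand side of \eqref{eq:pointwise} is nonnegative, so \eqref{eq:deficit} follows by monotone convergence.
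\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:balls}]
Constants depend on $n,\Lambda$. Since $\cP_\Lambda\ne\emptyset$, we have $m\geq\Lambda^{1-n}|\Sph^n|$.

It is proved in \cite[Section 3]{AX1} that, under \eqref{eq:u}, the profile
\[
I(v):=\inf\Big\{\int_{\p^*E}u^\gamma\,\dd A_g:\ \mu(E)=v\Big\}
\]
satisfies $I''I\leq-\frac{(I')^2}{n-1}-(n-1)$ in the viscosity sense on $(0,m)$. This is the isoperimetric profile of $(M,h,\mu)$. The function $y=I^{\frac n{n-1}}$ is positive, symmetric about $m/2$, and satisfies $y''\leq-ny^{\frac{2-n}n}$. Hence it is concave and $y(m/2)^{\frac{2n-2}n}\geq nm^2/8$. It follows that $I(v)\geq c\min\{v,m-v\}^{\frac{n-1}n}$, which implies \eqref{eq:Sobolev}. By Nash's argument \cite{SC}, the heat kernel $K_t$ of $L:=\Div\nabla$ with respect to $\mu$ then satisfies
\begin{equation}\label{eq:heat}
K_t\leq C(1+t^{-n/2}).
\end{equation}

Let $\Theta(t):=\int_t^\pi wk$, which is comparable to $t^{2-n}$ for small $t$, and let $\xi:=k^2\sin^2t$. Then $-\nabla\Theta(r)=wke+\xi Z$. By \eqref{eq:pointwise} and the computation of the boundary terms above, in the sense of distributions we have
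\begin{equation}\label{eq:Theta}
L\Theta(r)=J-(n-1)^2m\,\theta_p\,\delta_p,\qquad J:=a|e|^2+wQ+\xi-\xi'z\,(1+e_\nu).
\end{equation}
Minimizing over $e$ gives $J\geq-\xi'z-(\xi'z)^2/(4a)$. This lower bound is bounded away from $r=0$. Since $\xi=\big((n-1)\cos t+\frac{\sin t}z\big)^2$ and $n\geq3$, Lemma \ref{lem:model} shows that $-\xi'z\sim2a$ as $t\to0$. So the lower bound is asymptotic to $a$ there, and altogether
\[
J\geq c\,\Theta(r)-C.
\]
By the maximum principle and \eqref{eq:heat}, for all $T\in(0,1]$,
\[
\Theta(r_p(x))\leq C+C\int_0^\infty\exp(-ct)K_t(p,x)\,\dd t\leq CT^{1-n/2}+C\int_0^TK_t(p,x)\,\dd t.
\]
On $\cB_p(\eta)$ the left hand side is at least $c\eta^{2-n}$. Taking $T=C_1\eta^2$ with $C_1$ large, we conclude that for small $\eta$,
\begin{equation}\label{eq:domination}
\mathbf 1_{\cB_p(\eta)}(x)\leq C\eta^{n-2}\int_0^{C_1\eta^2}K_t(p,x)\,\dd t\qquad\text{for all }p\in\cP_\Lambda,\ x\in M.
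\end{equation}
The kernel $K_t$ is symmetric and has integral $1$. Integrating \eqref{eq:domination} in $x$ gives $\mu(\cB_p(\eta))\leq C\eta^n$, and integrating in $p$ gives \eqref{eq:overlap}. Estimate \eqref{eq:pseudoPoincare} follows from \eqref{eq:domination} and
\[
\iint K_t(q,x)|f(x)-f(q)|^2\,\dd\mu(x)\,\dd\mu(q)=2\int_Mf\big(f-\exp(tL)f\big)\leq2t\int_M|\nabla f|^2.
\]

Next, test \eqref{eq:Theta} against $\min\{\Theta(r),\Theta(\eta/2)\}$. Since $J\geq-C$, we get
\[
\int_{\{r>\eta/2\}}|\nabla\Theta(r)|^2\leq C\eta^{2-n}.
\]
As $|\Theta'|\geq c\eta^{1-n}$ on $[\eta/2,\eta]$, this is the gradient bound in \eqref{eq:ball_size}. Finally, apply \eqref{eq:flux} to a cutoff in $r$ that equals $1$ for $r\leq\eta/2$ and $0$ for $r\geq\eta$. This gives
\[
m-C\eta^n\leq C\eta^{-n}\int_{\cA_p(\eta)}|\nabla r|\leq C\eta^{-n/2}\mu(\cB_p(\eta))^{1/2},
\]
which is the remaining lower bound in \eqref{eq:ball_size}.
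\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{AX1} G. Antonelli and K. Xu, \emph{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.

\bibitem{AX2} G. Antonelli and K. Xu, \emph{Connected sum of manifolds with spectral Ricci lower bounds}, arXiv preprint, 2025.

\bibitem{Aubry} E. Aubry, \emph{Pincement sur le spectre et le volume en courbure de Ricci positive}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{BourCarron} V. Bour and G. Carron, \emph{A sphere theorem for three dimensional manifolds with integral pinched curvature}, Comm. Anal. Geom. 25 (2017).

\bibitem{CCMMR} X. Cabr\'e, G. Catino, L. Mari, P. Mastrolia and A. Roncoroni, \emph{Gradient estimates for the Green kernel under spectral Ricci bounds, and the stable Bernstein theorem in $\RR^4$}, arXiv:2604.14393.

\bibitem{CMT} G. Carron, I. Mondello and D. Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature}, Geom. Topol. 28 (2024).

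\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below, I and III}, J. Differential Geom. 46 (1997) and 54 (2000).

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable minimal hypersurfaces in $\RR^5$}, arXiv:2401.01492.

\bibitem{Colding96} T. H. Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. 124 (1996).

\bibitem{Colding12} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications, I}, Acta Math. 209 (2012).

\bibitem{DongSong} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, arXiv:2302.07414.

\bibitem{HongWang} H. Hong and G. Wang, \emph{Mixed radial volume comparison under spectral Ricci bounds}, arXiv:2609.02430.

\bibitem{KimPark} J. Kim and J. Park, \emph{Rigidity and volume pinching for the sharp gradient estimate in positive Ricci curvature}, arXiv:2609.03739.

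\bibitem{LiXia} J. Li and C. Xia, \emph{An integral formula for affine connections}, arXiv:1609.01008.

\bibitem{LiWang} P. Li and J. Wang, \emph{Weighted Poincar\'e inequality and rigidity of complete manifolds}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem{Manea} C. Manea, \emph{Sharp gradient estimates and monotonicity in positive Ricci curvature}, arXiv:2512.05467.

\bibitem{Mazet} L. Mazet, \emph{Stable minimal hypersurfaces in $\RR^6$}, arXiv:2405.14676.

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem{ShenYe} Y. Shen and R. Ye, \emph{On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. 85 (1996).

\bibitem{WY} W. Wylie and D. Yeroshkin, \emph{On the geometry of Riemannian manifolds with density}, arXiv:1602.08000.

\end{thebibliography}

\end{document}
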